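\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\H{\mathcal H}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\Y{\mathcal Y}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\N{\mathbb N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\def\step#1#2{\par\smallskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\\}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The failure of Plateau's laws for clusters with anisotropic density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $m\geq 2$ we construct smooth, uniformly convex norms on $\R^3$, arbitrarily ${\rm C}^1$-close to the Euclidean one, for which every minimal cluster enclosing between $2$ and $m$ volumes has infinitely many singular points along its triple curves.
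\end{abstract}

\maketitle

\section{Introduction}

Almost everything that is known about the shape of soap bubble clusters rests on Plateau's laws. Roughly speaking, they say that a minimal cluster is piecewise smooth: its boundary consists of finitely many smooth surfaces, which meet in threes along finitely many smooth curves, which in turn meet at finitely many vertices. When the cost of a surface depends on its normal, the angles change and new kinds of vertices may appear. It is natural to expect that piecewise smoothness survives, at least for smooth and elliptic energies. We prove that it does not, already for double bubbles.\par

Let us fix the setting. In the isoperimetric problem with double density, volume and perimeter are weighted by two functions $f(x)$ and $g(x,\nu)$. Since our result is a negative one, we consider the most favourable case, namely $f\equiv 1$ and $g(x,\nu)=\varphi(\nu)$, where $\varphi$ is an \emph{elliptic norm} on $\R^3$. By this we mean a norm which is ${\rm C}^\infty$ outside the origin and such that $D^2\varphi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\in\S^2$. An $m$-cluster $\E$ consists of $m$ essentially disjoint sets $E_1,\dots,E_m$ of finite perimeter and of finite, positive volume. These sets and the complement $E_0$ of their union are its \emph{chambers}. We put
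\begin{align*}
|\E|=\big(|E_1|,\dots,|E_m|\big)\,, && P(\E)=\frac 12\sum_{i=0}^m\int_{\partial^*E_i}\varphi(\nu_{E_i})\,d\H^2\,,
\end{align*}
and we call $\E$ \emph{minimal} if it minimizes $P$ among the clusters with the same volumes.\par

Almgren~\cite{Alm} proved that minimal clusters exist and are smooth outside an $\H^2$-negligible closed set. By Schoen, Simon and Almgren~\cite{SSA}, in $\R^3$ they are smooth wherever only two chambers meet. For the Euclidean norm, Plateau's laws were established by Taylor~\cite{Tay}, and the minimal double bubbles were identified in~\cite{HMRR}. For other norms, the equilibrium condition along a triple curve is classical, see~\cite{HC,BNR}, and Lawlor and Morgan~\cite{LM} found new minimizing cones, which are still piecewise smooth.\par

In the plane the anisotropic theory is well developed, starting from~\cite{MFG}. Franceschi, Pratelli and Stefani~\cite{FPS} proved that, for a very large class of double densities, minimal clusters consist of locally finitely many ${\rm C}^1$ arcs meeting at triple points. One of their assumptions is the $\eps-\eps^\beta$ property, which allows one to adjust the volumes at a controlled cost. It was proved for sets in~\cite{CP,PSa}, and for clusters in every dimension by Pratelli and Scattaglia~\cite{PS}. To our knowledge, it has remained open whether piecewise smoothness holds in $\R^3$, even for a norm.\par

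To state the answer, let $\Y$ be the partition of $\R^3$ into three wedges of $120^\circ$ around a line. We always write $\partial E_i$ for the closure of $\partial^*E_i$, and $\partial\E=\cup_i\partial E_i$.

\begin{defin}\label{defwild}
A \emph{triple point} of $\E$ is a point which belongs to the boundaries of exactly three chambers. It is \emph{regular} if, in a neighbourhood of it, $\E$ is the image of $\Y$ under a ${\rm C}^1$ diffeomorphism, and it is \emph{wild} otherwise. We call $W=W^{(0)}$ the set of the wild points, and $W^{(n+1)}$ the set of the non-isolated points of $W^{(n)}$.
\end{defin}

Notice that no condition on the angles is imposed at regular points. For the Euclidean norm, $W$ is empty.

\begin{theorem}\label{main}
Let $m\geq 2$, $n\in\N$ and $\delta>0$. There is a non-empty set of elliptic norms $\varphi$ on $\R^3$, open with respect to the ${\rm C}^2(\S^2)$ distance and satisfying $\|\varphi-1\|_{{\rm C}^1(\S^2)}<\delta$, with the following property. Let $\E$ be any minimal $m'$-cluster, with $2\leq m'\leq m$ and with arbitrary volumes. Then there is an open ball which meets only three chambers, in which the triple points form a $1$-dimensional topological manifold, and which contains a point of $W^{(n)}$.
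\end{theorem}

Thus the wild points are not vertices of a new kind, since the triple curve does not branch at them. They accumulate, their accumulation points accumulate, and so on up to any prescribed order. They cannot be removed by changing the volumes or by perturbing the norm. The simplest instance is the following.

\begin{corol}\label{double}
There is a real-analytic elliptic norm on $\R^3$ for which every minimal double bubble, whatever its volumes, has infinitely many wild points.
\end{corol}

The proof rests on three observations. First, equilibrium only requires the sum of the three vectors $D\varphi(\nu_k)$ to be tangent to the triple curve. This tangential force has no planar counterpart, and it may push the curve to coil into a helix. If the Wulff shape is a slightly rounded polyhedron, then wherever the force is not too small a junction can resist only if two of its sheets are almost parallel to faces. A regular triple arc is then locked in one of finitely many positions. Second, for a norm close to the Euclidean one the triple curve must turn on a large scale. A priori this says nothing about its tangents, since the orientation could drift through the scales, but we can control the drift by means of conservation laws. Third, the curve cannot pass from one locked position to another through an isolated corner.\par

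The paper is organized as follows. Section~\ref{sectec} contains the notation and the known results that we use. In Section~\ref{sec:norms} we construct the norms. In Section~\ref{sec:limit} we prove an $\eps-\eps$ property which is uniform in the norm and in the volumes, and we use it to pass to a Euclidean limit. Sections~\ref{sec:select} and~\ref{sec:corner} deal with the second and the third observation, and Section~\ref{sec:proof} concludes the proof.

\subsection{Notation and known results\label{sectec}}

All our norms satisfy $1/2\leq\varphi\leq 2$ on $\S^2$. For an elliptic norm we set
\[
a(\nu)=\sqrt{\det\big(D^2\varphi(\nu)|_{\nu^\perp}\big)}\,,\qquad \nu\in\S^2\,.
\]
Since norms are even, the exterior chamber plays no special role in local arguments. In a region which meets only three chambers we number them $1,2,3$, with indices modulo $3$, and we call $T$ the set of the triple points. The \emph{$k$-th sheet} is $\Sigma_k=(\partial E_{k+1}\cap\partial E_{k+2})\setminus T$, oriented by the normal which points from $E_{k+1}$ to $E_{k+2}$.\par

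A \emph{flat junction} is the image of $\Y$ under an invertible linear map. Its sheets are half-planes with a common edge. Let $\nu_k$ be the normal of the $k$-th sheet, and $\eta_k$ the unit vector contained in this sheet and orthogonal to the edge. There is a unit vector $\tau$ along the edge such that $\nu_k=\tau\times\eta_k$ for every $k$. We write $N=(\nu_1,\nu_2,\nu_3)$ and $|N-N'|=\max_k|\nu_k-\nu_k'|$. We place $\Y$ so that
\begin{equation}\label{refY}
\tau=(0,0,1)\,,\qquad \eta_k=\big(\cos(2k\pi/3),\,\sin(2k\pi/3),\,0\big)\,.
\end{equation}
Every flat junction with equal angles is $R\Y$ for a unique rotation $R$. At a regular point $x$, the blow-ups of a cluster converge to a flat junction, whose triple $N(x)=(\nu_1(x),\nu_2(x),\nu_3(x))$ depends continuously on $x$. Matrices are measured in the operator norm.\par

A partition $\E$ of $\R^3$ into $m+1$ sets of locally finite perimeter is \emph{$\Lambda$-minimal} if
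\[
P(\E;B)\leq P(\F;B)+\Lambda\sum\nolimits_i|E_i\Delta F_i|
\]
whenever $\F$ differs from $\E$ only in a compact subset of a ball $B$ of radius $1/4$. It is \emph{locally minimal} if this holds with $\Lambda=0$ in every ball. We use the following standard facts.

\begin{enumerate}[(F1)]
\item Minimal clusters exist for all volumes, and they are bounded~\cite[Chapter~VI]{Alm}.

\item If $\E$ is $\Lambda$-minimal, $x\in\partial E_i$ and $r<r_*(m,\Lambda)$, then
\[
|E_i\cap B(x,r)|\geq cr^3\,,\qquad cr^2\leq\H^2\big(\partial\E\cap B(x,r)\big)\leq r^2/c\,,
\]
with $c=c(m)>0$. For locally minimal partitions this holds for every $r$. These are the usual consequences of the infiltration lemma~\cite[Lemma~30.2]{Mag}, whose proof only uses that $\varphi$ is even and bounded from above and below.

\item If $\E^j$ is $\Lambda$-minimal for $\varphi_j$ and $\varphi_j\to\varphi$, then a subsequence converges in $L^1_{\rm loc}$ to a partition which is $\Lambda$-minimal for $\varphi$. The boundary of each chamber converges locally in the Hausdorff sense, and its perimeter measure converges weakly*. The same holds for blow-ups $(\E^j-x_j)/r_j$ with $r_j\to 0$, and then the limit is locally minimal. This follows from~(F2) and from the gluing argument of~\cite[Theorem~21.14]{Mag}.

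\item If $\E$ is a minimal cluster for an elliptic norm, each sheet $\Sigma_k$ is a smooth surface~\cite{Alm,SSA,Bom}. Let $A=\nabla\nu$ be its shape operator and $G=D^2\varphi(\nu)|_{\nu^\perp}$. Then $H_k=\tr(GA)$ is constant, with $|H_k|\leq 2\Lambda$ if $\E$ is $\Lambda$-minimal, and
\begin{equation}\label{firstvar}
\int_{\Sigma_k}\varphi(\nu)\Div X-D\varphi(\nu)\cdot(DX^T\nu)=H_k\int_{\Sigma_k}X\cdot\nu
\end{equation}
for compactly supported vector fields $X$ vanishing near $T$. Moreover, setting
\begin{equation}\label{secondvar}
Lu=\Div_{\Sigma_k}(G\nabla u)+\tr(GA^2)\,u\,,\qquad Q(u)=\int_{\Sigma_k}G\nabla u\cdot\nabla u-\tr(GA^2)\,u^2\,,
\end{equation}
one has $Q(u)\geq 0$ for every $u\in{\rm C}^\infty_c(\Sigma_k)$ with zero mean, and $L(\nu\cdot e)=0$ for every $e\in\R^3$, see~\cite{KP}.
\end{enumerate}

We also need three classical theorems. The first is due to Taylor~\cite{Tay}; its version for partitions is~\cite[Theorem~1.1]{LeM}. The last assertion follows from~\cite{KNS}, see also~\cite[Section~2.8]{MN}.

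\begin{theorem}[Taylor's Theorem]\label{taylor}
Let $\F$ be $\Lambda$-minimal for the Euclidean norm. At each point of $\partial\F$ the tangent cone is a plane, a rotation of $\partial\Y$, or the cone over the edges of a regular tetrahedron, and near that point $\partial\F$ is a ${\rm C}^1$ diffeomorphic image of this cone. If the faces of $\F$ have constant mean curvature, then near triple points the diffeomorphism can be taken ${\rm C}^\infty$.
\end{theorem}

The second is the one-dimensional case of the topological disk theorem~\cite{Rei}, see also~\cite[Theorem~1.1]{DT}. An \emph{arc} is a homeomorphic image of $[0,1]$.

\begin{theorem}[Reifenberg's Theorem]\label{reif}
There is $\eps_0>0$ with the following property. Let $T\subseteq\R^3$ be closed and $x\in T$. Assume that, for all $y\in T\cap B(x,10r)$ and $s\leq 10r$, the set $T$ is within Hausdorff distance $\eps_0s$, inside $B(y,s)$, from some line through $y$. Then there is an arc $\Gamma$, with endpoints outside $B(x,r)$, such that $T\cap B(x,r)\subseteq\Gamma\subseteq T\cap B(x,2r)$.
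\end{theorem}

The third is the solution of the Minkowski problem. We refer to~\cite[Chapter~8]{Sch} for existence, uniqueness and continuity, and to~\cite{CY} for regularity.

\begin{theorem}[Minkowski problem]\label{mink}
Every finite even measure on $\S^2$ which is not concentrated on a great circle is the surface area measure of a unique origin-symmetric convex body. The support function $\varphi$ of this body depends continuously on the measure, from the weak* to the uniform topology. If the measure has a smooth positive density $f$, then $\varphi$ is an elliptic norm and $a^2=f$.
\end{theorem}

\section{First step: the construction of the norms\label{sec:norms}}

We begin with a necessary condition for the minimality of a flat junction. It plays the role that Agmon's condition plays at the free boundary of an elastic body.

\begin{lemma}\label{helix}
Let a flat junction be locally minimal for an elliptic norm $\varphi$, and set $a_k=a(\nu_k)$ and $\lambda=\tau\cdot\sum_kD\varphi(\nu_k)$. Then
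\begin{equation}\label{stab}
\lambda^2\leq a_1a_2+a_2a_3+a_3a_1\,.
\end{equation}
\end{lemma}
\begin{proof}
We parametrize the $k$-th sheet by $s\eta_k+t\tau$, with $s>0$. Let $Z\in{\rm C}^\infty_c(\R;\tau^\perp)$, and let $f_k(s,t)$ be smooth, compactly supported functions on $\{s\geq 0\}$ with $f_k(0,t)=Z(t)\cdot\nu_k$. There is a compactly supported Lipschitz field $X$, smooth on each closed sheet, such that $X=Z$ on the edge and $X\cdot\nu_k=f_k$ on the $k$-th sheet. After the deformation ${\rm Id}+\eps X$, the energy density of this sheet is $\varphi\big((\tau+\eps X_t)\times(\eta_k+\eps X_s)\big)$. The component of $X_t\times\eta_k+\tau\times X_s$ orthogonal to $\nu_k$ is $-\nabla f_k$, and $D^2\varphi(\nu_k)\nu_k=0$. Hence the coefficient of $\eps^2$ in the density is
\[
\frac 12\,D^2\varphi(\nu_k)\nabla f_k\cdot\nabla f_k+D\varphi(\nu_k)\cdot(X_t\times X_s)\,.
\]
Since $2X_t\times X_s=(X\times X_s)_t-(X\times X_t)_s$, and $Z\times Z'$ is parallel to $\tau$, minimality gives
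\begin{equation}\label{quad}
\sum_k\int_{\{s>0\}}D^2\varphi(\nu_k)\nabla f_k\cdot\nabla f_k+\lambda\int_\R\tau\cdot(Z\times Z')\,dt\geq 0\,.
\end{equation}
A linear change of variables which fixes the edge pointwise turns the $k$-th integral into $a_k$ times the Dirichlet integral. By approximation, we may take $f_k$ harmonic in the new variables. We choose $Z(t)=\chi(t/\ell)(u\cos t+v\sin t)$, with $u,v\in\tau^\perp$ and a cut-off function $\chi$. Dividing~\eqref{quad} by $\ell\int\chi^2$ and letting $\ell\to\infty$, we find
\[
\frac{S(u)+S(v)}2+\lambda\,\tau\cdot(u\times v)\geq 0\,,\qquad\hbox{where}\quad S(u)=\sum\nolimits_ka_k(u\cdot\nu_k)^2\,.
\]
If $u,v$ is an $S$-orthonormal basis of $\tau^\perp$, then $\tau\cdot(u\times v)=\pm(\det S)^{-1/2}$, and both signs occur. Therefore $\lambda^2\leq\det S=\sum_{k<l}a_ka_l|\nu_k\times\nu_l|^2$, which implies~\eqref{stab}.
\end{proof}

For the Euclidean norm $\lambda$ is always zero. We now look for a perturbation for which $\lambda$ cannot vanish identically along any curved Euclidean junction. Let $\{\omega_i\}_{i\geq 1}$ be dense in $\S^2$, let $q_i=2-1/(i+1)$, and let $\psi$ be the even, positively $1$-homogeneous function such that
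\[
\psi(\nu)=\sum_{i\geq 1}\frac{2^{-i}}{q_i+1}\,|\nu\cdot\omega_i|^{q_i+1}\qquad\forall\,\nu\in\S^2\,.
\]
It is of class ${\rm C}^2$ outside the origin. For the triple $N$ of a flat junction we define
\begin{equation}\label{defmu}
\mu(N)=\tau\cdot\sum_kD\psi(\nu_k)=\sum_{i\geq 1}2^{-i}(\tau\cdot\omega_i)\sum_k\langle\nu_k\cdot\omega_i\rangle^{q_i}\,,
\end{equation}
where $\langle s\rangle^q=|s|^{q-1}s$. The function $\mu$ is Lipschitz near the triples with equal angles.

\begin{lemma}\label{nonzero}
Let $N(t)$ be a smooth, non-constant curve of triples with equal angles. Then there is some $t$ such that $N'(t)\neq 0$ and $\mu(N(t))\neq 0$.
\end{lemma}
\begin{proof}
We restrict to an open interval in which, say, $\nu_1'\neq 0$, and we show that $\mu(N(t))$ is not smooth there. Write~\eqref{defmu} as $\mu(N(t))=\sum_i2^{-i}g_i(t)$. Around any $t_0$ we have
\[
g_i(t_0+s)=g_i(t_0)+g_i'(t_0)s+\gamma_i\langle s\rangle^{q_i}+O(s^2)\,,\qquad
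\gamma_i=(\tau\cdot\omega_i)\sum_{k:\,\nu_k\cdot\omega_i=0}\langle\nu_k'\cdot\omega_i\rangle^{q_i}\,,
\]
where $\gamma_i$ is evaluated at $t_0$ and the remainder may depend on $i$.\par

We can choose $t_0$ so that some $\gamma_i$ is not zero. Indeed, fix $t_1$ and a unit vector $\omega\perp\nu_1(t_1)$ which is not orthogonal to any of $\nu_1',\,\nu_2,\,\nu_3,\,\tau$ at $t_1$. If $\omega_i$ is close enough to $\omega$, then $\nu_1\cdot\omega_i$ vanishes at some $t_0$ close to $t_1$, while the other four products do not.\par

For this $t_0$, let $i$ be the first index with $\gamma_i\neq 0$. The functions $g_l$ with $l>i$ are uniformly bounded in ${\rm C}^{1,q_{i+1}-1}$ near $t_0$. Hence $\mu(N(t_0+s))$ is the sum of an affine function, of $2^{-i}\gamma_i\langle s\rangle^{q_i}$, and of $O(|s|^{q_{i+1}})$. Since $1<q_i<q_{i+1}<2$, it is not smooth.
\end{proof}

We can now define our norms. Their Wulff shapes should be thought of as polyhedra with many small faces, slightly rounded.

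\begin{defin}\label{faceted}
An elliptic norm $\varphi$ is \emph{$\delta$-faceted} if $\|\varphi-1\|_{{\rm C}^1(\S^2)}<\delta$ and there are $\kappa>0$, $0<\sigma<\delta$ and a finite set $V=-V\subseteq\S^2$ with the following properties, where $D_v=\{\nu\in\S^2:\,|\nu-v|\leq\sigma\}$ is called the \emph{cap} centered at $v\in V$.
\begin{enumerate}[i)]
\item Distinct points of $V$ have distance larger than $10\sigma$, and $|\det(v,v',v'')|>10\sigma$ whenever $v,v',v''\in V$ are pairwise non-parallel.
\item $|D\varphi(\nu)-\nu-\kappa D\psi(\nu)|<\kappa\delta/6$ for every $\nu\in\S^2$.
\item $a(\nu)a(\nu')<\kappa^2\delta^2/12$ for all $\nu,\nu'\in\S^2$ such that $\nu$ is not in the interior of a cap.
\end{enumerate}
\end{defin}

\begin{lemma}\label{norms}
For every $0<\delta<1/2$, the $\delta$-faceted norms form a non-empty, ${\rm C}^2$-open set of elliptic norms. If a flat junction is locally minimal for such a norm and $|\mu(N)|\geq\delta$, then at least two of its normals belong to caps.
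\end{lemma}
\begin{proof}
Openness is clear, since the conditions on $\varphi$ are strict inequalities on compact sets. To find an example, take $\kappa$ so small that $\bar\varphi=|\cdot|+\kappa\psi$ is a norm with $\|\bar\varphi-1\|_{{\rm C}^1(\S^2)}<\delta$. Let $\bar S$ be the surface area measure of the body with support function $\bar\varphi$. Uniform convergence of differentiable convex functions to a ${\rm C}^1$ limit implies local uniform convergence of the gradients. So, by Theorem~\ref{mink}, $\bar S$ has a weak* open neighbourhood $\mathcal U$ such that every smooth, positive, even density in $\mathcal U$ produces an elliptic norm satisfying $\|\varphi-1\|_{{\rm C}^1(\S^2)}<\delta$ and~ii).\par

We choose in $\mathcal U$ an even measure with finite support $V$, such that any three pairwise non-parallel points of $V$ are linearly independent. We take $\sigma<\delta$ so small that~i) holds. Then we mollify the measure, obtaining a smooth even density $f_0\geq 0$ in $\mathcal U$ supported in the interior of the caps. For small $t>0$, the norm associated with $f_0+t$ also satisfies~iii), because for the relevant $\nu,\nu'$ one has $a(\nu)^2a(\nu')^2\leq t(t+\max f_0)$.\par

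Finally, consider a junction as in the statement. Since $\tau\cdot\nu_k=0$, property~ii) gives $|\lambda-\kappa\mu(N)|<\kappa\delta/2$, hence $|\lambda|>\kappa\delta/2$. By~\eqref{stab} there are $k\neq l$ with $a_ka_l>\kappa^2\delta^2/12$, and by~iii) both $\nu_k$ and $\nu_l$ belong to caps.
\end{proof}

\section{Second step: the Euclidean limit\label{sec:limit}}

To treat all the volumes with a single norm, we need an $\eps-\eps$ property whose constant depends only on $m$. We obtain it by making Almgren's volume-fixing argument~\cite{Alm} quantitative.

\begin{lemma}[Uniform $\eps-\eps$ property]\label{epseps}
There is $\Lambda=\Lambda(m)$ with the following property. If $\E$ is a minimal $m$-cluster for an elliptic norm and $|E_i|\geq 1$ for every $i$, then
\begin{equation}\label{penal}
P(\E)\leq P(\F)+\Lambda\big||\F|-|\E|\big|
\end{equation}
for every $m$-cluster $\F$ with $|F_i|\geq 1/2$ for every $i$. In particular, $\E$ is $\Lambda$-minimal.
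\end{lemma}
\begin{proof}
The constants in this proof depend only on $m$. Replacing $\E$ inside a unit ball by $m+1$ parallel slabs with the same volumes, we see that
\begin{equation}\label{cubearea}
\H^2(\partial\E\cap\mathcal Q)\leq C\qquad\hbox{for every unit cube $\mathcal Q$}\,.
\end{equation}

\step{I}{Each chamber fills a definite portion of some unit cube.}
Fix $1\leq i\leq m$. We claim that $\H^2(\partial^*E_i)\leq C|E_i|$. Let $E_l$ be the chamber which shares the largest area with $E_i$. Merging $E_i$ into $E_l$ saves at least $\H^2(\partial^*E_i)/2m$, so it is enough to restore the volumes at a cost $C|E_i|$. If $l=0$, we add a distant ball. Otherwise, let $U=E_i\cup E_l$. Averaging over translations, we find a grid of unit cubes with $\sum_{\mathcal Q}\H^2(U\cap\partial\mathcal Q)\leq 6|U|$. We order the cubes with $|U\cap\mathcal Q|>0$ by increasing ratio $\H^2(U\cap\partial\mathcal Q)/|U\cap\mathcal Q|$. In this order we assign the sets $U\cap\mathcal Q$ to the $i$-th chamber until the volume $|E_i|$ is reached, cutting the last one by a plane. The new wall has area at most $6|E_i|+C\leq C|E_i|$, and the claim follows.\par

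By the relative isoperimetric inequality, if $|E_i\cap\mathcal Q|\leq c_0\leq 1/2$ for all the cubes of a grid, then $\H^2(\partial^*E_i)\geq c\,c_0^{-1/3}|E_i|$. Thus, for a suitable $c_0=c_0(m)\leq 1/2$, some unit cube satisfies $|E_i\cap\mathcal Q|\geq c_0$.

\step{II}{The volume-fixing vector fields.}
Let $\alpha\in\R^m$ be a unit vector, $\alpha_0=0$, and $u=\sum_i\alpha_i\chi_{E_i}$. The numbers $\alpha_0,\dots,\alpha_m$ split into two groups separated by a gap of length at least $m^{-3/2}$. Let $U$ be the union of the chambers in the group which does not contain $\alpha_0$. Since $U$ is bounded, by Step~I and by continuity there is a unit cube $\mathcal Q$ with $|U\cap\mathcal Q|=c_0$. Then $u$ has distance at least $c$ in $L^1(\mathcal Q)$ from every constant, and it is bounded in $BV(\mathcal Q)$ by~\eqref{cubearea}. By the compactness of the embedding of $BV(\mathcal Q)$ in $L^1(\mathcal Q)$, there is $X\in{\rm C}^1_c(\mathcal Q;\R^3)$ with $\|X\|_{{\rm C}^1}\leq 1$ and $\int u\Div X\geq c$. Using~\eqref{cubearea} again, we deduce that the convex set
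\[
\bigg\{\Big(\int_{E_i}\Div X\Big)_{1\leq i\leq m}:\ X\in{\rm C}^1_c(\R^3;\R^3),\ \int_{\partial\E}|DX|\leq 1\bigg\}
\]
has support function at least $c$ on unit vectors, so it contains the open ball of radius $c$. Hence there are fields $X_1,\dots,X_m$ with $\int_{E_i}\Div X_l=\delta_{il}$ and $\int_{\partial\E}|DX_l|\leq C$.

\step{III}{Conclusion.}
Let $p(v)$ be the minimal perimeter for the volumes $v$. For small $t\in\R^m$, the map ${\rm Id}+\sum_lt_lX_l$ changes the volumes of $\E$ by $t+O(|t|^2)$ and its perimeter by at most $C|t|$. By the inverse function theorem, $p(v')\leq p(v)+C|v'-v|$ for all $v'$ close enough to $v=|\E|$. By scaling, the same holds at every point of the convex set $\{v:\,\min_iv_i\geq 1/2\}$. Moreover $p$ is continuous, because one can pass from any volumes to nearby ones by slightly shrinking a minimal cluster and adding small distant balls. Therefore $p$ is $C$-Lipschitz on this convex set, which gives~\eqref{penal}.
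\end{proof}

\begin{lemma}\label{limit}
Let $\varphi_j$ be elliptic norms converging to the Euclidean one. Let $\E^j$ be minimal $m$-clusters for $\varphi_j$, with $m\geq 2$, whose smallest chamber $E_1^j$ has unit volume. Up to translations and to a subsequence, $\E^j$ converges to a Euclidean $\Lambda$-minimal partition $\F$ which has a triple point $z$ with the following properties: $\mu(N(z))\neq 0$, and $N$ is not constant along the triple curve of $\F$ in any neighbourhood of $z$.
\end{lemma}
\begin{proof}
We split the proof into two steps.

\step{I}{For large $j$, at least three chambers meet at some point of $\partial E_1^j$.}
We use a classical sliding argument. If the claim fails for some $j$, then by~(F4) the set $\partial\E^j$ has a connected component $S$ which is a smooth closed surface, at positive distance from the rest. The rest is not empty, because $m\geq 2$. If part of it lies outside $S$, we translate $S$ and everything it encloses until it first touches that part. Otherwise, we translate $\partial\E^j\setminus S$ and everything it encloses until it first touches $S$.\par

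Volumes and perimeter do not change before the contact, so at the contact we still have a minimal cluster. No perimeter can be lost. Hence the new boundary is the union of the two parts, and they overlap in an $\H^2$-negligible set. By~(F2), applied to the original cluster, its area in all small balls $B(x_j,r)$ around a contact point is at least $(\pi+c/2)r^2$.\par

Suppose that this happens for infinitely many $j$, and blow up at $x_j$ with radii tending to $0$ fast enough. By~(F3) we get a Euclidean locally minimal partition whose tangent cone at the origin contains a plane, but has larger density than a plane. This contradicts Theorem~\ref{taylor}.

\step{II}{The limit has a non-constant junction.}
We move the point given by Step~I to the origin, and we let $\F$ be a limit given by Lemma~\ref{epseps} and~(F3). The chamber $F_1$ has volume at most $1$, so it is bounded by~(F2), and at least three chambers meet at $0\in\partial F_1$. The gluing argument of~(F3), applied to~\eqref{penal}, shows that $\F$ is minimal under compactly supported variations which preserve the volumes. Thus its faces have constant mean curvature, and Theorem~\ref{taylor} applies in full.\par

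In particular, the boundary of some face of $F_1$ contains a closed curve made of finitely many triple curves. Suppose that $N$ is constant along each of them. Then they are segments, and the normal of the face is constant along each one. This normal is continuous at the vertices, so the curve is a closed planar polygon. At every vertex it turns in the same sense by the angle $\arccos(1/3)$. This is impossible, since $\arccos(1/3)/\pi$ is irrational. So $N$ is not constant along some triple curve, and Lemma~\ref{nonzero} provides the point $z$.
\end{proof}

\section{Third step: the Selection Lemma\label{sec:select}}

Throughout this section, $\E^j$, $\F$ and $z$ are as in Lemma~\ref{limit}, and $\varphi_j\to 1$ in ${\rm C}^1(\S^2)$. We fix a small ball $B$ centered at $z$ such that $\F$ is diffeomorphic to $\Y$ in the concentric ball $3B$. For large $j$ only three chambers of $\E^j$ meet $2B$. We call $\Sigma_k^j$ the sheets and $T^j$ the set of the triple points in $2B$, often dropping the index $j$. Our goal is to show that every orientation which the junction has at some scale is approximately kept, at some point, at all smaller scales.\par

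The tool is a set of conservation laws. For a Lipschitz function $\zeta$ compactly supported in $2B$, with tangential gradient $\nabla\zeta$, we define the vectors
\begin{align*}
\Phi_k(\zeta)=\int_{\Sigma_k}\big(D\varphi(\nu)\cdot\nabla\zeta\big)\nu-\varphi(\nu)\nabla\zeta+H_k\zeta\nu\,, && J(\zeta)=\int_{\Sigma_3}\nu\times\nabla\zeta\,.
\end{align*}
We call $M(\zeta)$ the matrix with columns $\Phi_3(\zeta)$, $(\Phi_1(\zeta)-\Phi_2(\zeta))/\sqrt 3$ and $J(\zeta)$. By~\eqref{firstvar} with $X=\zeta e$, and by Stokes' Theorem,
\begin{equation}\label{conserv}
M(\zeta)=0\qquad\hbox{if $\zeta$ vanishes near $T$}\,.
\end{equation}
For the Euclidean norm and the junction $R\Y$, with edge $\ell$, one finds $\Phi_k(\zeta)=\eta_k\int_\ell\zeta$ and $J(\zeta)=\tau\int_\ell\zeta$. By~\eqref{refY}, in this case
\begin{equation}\label{flatflux}
M(\zeta)=R\int_\ell\zeta\,d\H^1\,.
\end{equation}

\begin{lemma}\label{blow}
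Let $x_j\in T^j\cap\frac 32B$ and $r_j\to 0$. Up to a subsequence, $(\E^j-x_j)/r_j$ converges to $R\Y$ for some rotation $R$. The rescaled sheets converge as oriented varifolds, and the rescaled sets $T^j$ converge locally in the Hausdorff sense to the edge. The last two assertions also hold for the convergence of $\E^j$ to $\F$ in $2B$.
\end{lemma}
\begin{proof}
The limit is a Euclidean locally minimal partition with three chambers, all having the origin in their boundary. By the monotonicity formula and~(F2), its blow-ups and its blow-downs at the origin are locally minimal cones with exactly three chambers. The tetrahedral cone needs four chambers, so by Theorem~\ref{taylor} they are all rotations of $\Y$. Hence the density ratio is constant, and the limit is itself such a cone.\par

By~(F3) and Reshetnyak's continuity theorem, the boundary of each chamber converges as an oriented varifold. The same is true for each sheet, because the edge carries no area and, near any other point, at most two chambers are eventually present. Limits of triple points lie on the edge by~(F3). Conversely, suppose that a ball centered on the edge contains no triple points along a subsequence. For a smooth bump function $\zeta$ in this ball we have $J(\zeta)=0$ by~\eqref{conserv}, while in the limit $J(\zeta)\neq 0$, which is absurd. The same argument, with small balls, applies to $\E^j\to\F$.
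\end{proof}

Arguing by contradiction, Lemma~\ref{blow} shows that Theorem~\ref{reif} applies to $T^j$ at all the points of $T^j\cap B$ and for all radii up to some $r_1>0$, provided that $j$ is large. Here $r_1$ does not depend on $j$. Thus $T\cap B$ is a $1$-dimensional topological manifold, and
\begin{equation}\label{turning}
\begin{gathered}
\hbox{any $y\in T\cap B$ and $y'\in T$ with $0<|y-y'|<r_1/2$}\\
\hbox{are joined by an arc in $T\cap B(y,3|y-y'|)$\,.}
\end{gathered}
\end{equation}
Given $r_0<r_1/20$, we call \emph{short arc} any arc $I\subseteq T\cap B$ with diameter less than $r_0$, and we denote by $d(I)$ the distance between its endpoints. Since $T\cap B(y,r_1)$ lies in a single arc, a short arc coincides with the one given by~\eqref{turning} for its endpoints, so its diameter is at most $6d(I)$. For each short arc we fix one of its points equidistant from the endpoints. This point splits it into two \emph{halves}.

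\begin{lemma}\label{flux}
For every $\eps>0$ there are $r_0>0$ and $j_0$ with the following property. For $j\geq j_0$, one can associate with each short arc $I$ a matrix $M(I)$ and a rotation $R(I)$ such that, calling $N(I)$ the triple of $R(I)\Y$,
\begin{enumerate}[i)]
\item if $I',I''$ are the halves of $I$, then $M(I)=M(I')+M(I'')$ and $\frac 12d(I)\leq d(I')\leq\frac 23d(I)$;
\item $|M(I)-d(I)R(I)|\leq\eps\,d(I)$;
\item $|R(I)-R(I')|\leq\eps$ whenever $I\cap I'\neq\emptyset$ and $1/2\leq d(I)/d(I')\leq 2$;
\item if $x\in T\cap B$ is regular, then $|N(x)-N(I)|\leq\eps$ for all sufficiently small arcs $I\ni x$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat the rotations first.

\step{I}{Definition of $R(I)$.}
We pick an endpoint $y$ of $I$, and we let $R(I)$ be a rotation minimizing the $L^1(B(0,1))$ distance between $(\E-y)/d(I)$ and $R\Y$. By Lemma~\ref{blow}, this distance is as small as we wish if $j_0$ is large and $r_0$ is small. Property~iii) follows by contradiction from the same lemma, because $R\Y$ is invariant under dilations and under translations along its edge, and it determines $R$. The bounds on $d(I')$ in~i) follow as well, since in the limit the splitting point becomes the midpoint. If $I$ shrinks to a regular point $x$, then $(\E-y)/d(I)$ converges to the tangent junction at $x$. A flat junction which is $L^1$-close to $R\Y$ has its normals close to those of $R\Y$, so~iv) holds.

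\step{II}{Definition of $M(I)$.}
Consider bounded, compactly supported functions $\zeta$ which are locally Lipschitz outside a finite set $Z\subseteq T$, with $|\nabla\zeta|\leq C/\dist(\cdot,Z)$. By~(F2), for $y\in Z$ and small $s$ we have
\begin{equation}\label{pole}
\int_{\partial\E\cap B(y,s)}\frac{d\H^2(x)}{|x-y|}\leq Cs\,,
\end{equation}
so $M(\zeta)$ is well defined. Moreover, $M(\zeta)=0$ if $\zeta=0$ on $T\setminus Z$. Indeed, by~\eqref{pole} we can cut $\zeta$ off near $Z$ with an arbitrarily small error. We then apply~\eqref{conserv} to $(\zeta-s)_+-(-\zeta-s)_+$ and let $s\to 0$.\par

Given $I$, with set of endpoints $Z$, let $d_1=\dist(\cdot,I)$ and $d_2=\dist(\cdot,T\setminus I)$, and define
\[
\zeta_I=\bigg(1-\frac{d_1}{d(I)}\bigg)_+\frac{d_2}{d_1+d_2}\,,\qquad M(I)=M(\zeta_I)\,.
\]
Every arc in $T$ joining $I$ with the closure of $T\setminus I$ meets $Z$. Hence~\eqref{turning} gives $\dist(\cdot,Z)\leq 4(d_1+d_2)$ on the support of $\zeta_I$, and so $|\nabla\zeta_I|\leq C/\dist(\cdot,Z)$ with an absolute constant. On $T\setminus Z$, the function $\zeta_I$ is the characteristic function of $I$. Therefore $\zeta_I-\zeta_{I'}-\zeta_{I''}$ vanishes on $T$ outside three points, and the additivity in~i) follows.

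\step{III}{Proof of~ii).}
If~ii) fails for every choice of $r_0$ and $j_0$, it fails for some arcs $I_j\subseteq T^j$ with $j\to\infty$ and $d(I_j)\to 0$. We rescale so that $d(I_j)=1$ and the chosen endpoint is the origin. The constants $H_k$ then tend to $0$. By Lemma~\ref{blow} we may assume that the clusters converge to $R\Y$, with edge $\ell$, and that $R(I_j)\to R$. It is enough to prove that $M(I_j)\to R$.\par

Let $f_j$ be equi-Lipschitz functions supported in a fixed ball. By~\eqref{conserv}, for large $j$ we can multiply $f_j$ by a cut-off function of the $s$-neighbourhood of $\ell$ without changing $M(f_j)$. The relevant area in this neighbourhood is eventually at most $Cs$. Letting $j\to\infty$ and then $s\to 0$, we get $\limsup_j|M(f_j)|\leq C\limsup_j\|f_j\|_\infty$. For a fixed smooth function, $M$ converges to the value~\eqref{flatflux} by Lemma~\ref{blow}. By approximation, if $f_j\to f$ uniformly then
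\begin{equation}\label{convflux}
M(f_j)\to R\int_\ell f\,d\H^1\,.
\end{equation}
Up to a subsequence, the endpoints of $I_j$ converge to those of a unit segment in $\ell$. Away from these two points, the functions $\zeta_{I_j}$ are locally equi-Lipschitz and converge to some $\zeta$. On $\ell$ minus the two points, $\zeta$ is continuous and takes only the values $0$ and $1$. It has bounded support, so it vanishes on the two half-lines. It equals $1$ inside the segment, because the sets $I_j$ are connected and so their limit contains the segment. By~\eqref{pole}, cutting $\zeta_{I_j}$ off in balls of radius $s$ around the two points changes $M(I_j)$ by at most $Cs$. Hence~\eqref{convflux} gives $M(I_j)\to R$.
\end{proof}

Property~iii) alone would allow the rotations to drift arbitrarily far through the scales. What prevents this is that $M$ is additive and always close to a multiple of a rotation. A martingale with small steps and with this constraint has to spread equally in all directions, much as in L\'evy's characterization of Brownian motion. So some branch always turns back.

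\begin{lemma}[Selection Lemma]\label{select}
Let $\theta>0$ be smaller than an absolute constant, and apply Lemma~\ref{flux} with $\eps=\theta^3$. For every short arc $I$ there is a sequence $I=I_0\supseteq I_1\supseteq\cdots$, in which each arc is a half of the previous one, such that $|R(I_i)-R(I)|\leq 10\theta$ for every $i$.
\end{lemma}
\begin{proof}
We write the rotations near $R(I)$ as $R=R(I)\exp(\theta w^\times)$, where $w\in\R^3$, $|w|\leq 10$, and $w^\times\xi=w\times\xi$. The matrix $\exp(\theta w^\times)$ has trace $3+O(\theta^2)$, antisymmetric part $\theta w^\times+O(\theta^3)$, and traceless symmetric part
\[
\frac{\theta^2}2\bigg(w\otimes w-\frac{|w|^2}3\,{\rm Id}\bigg)+O(\theta^4)\,.
\]
Consequently, for every harmonic polynomial $h$ of degree at most $2$ with bounded coefficients, there is a \emph{linear} functional $\mathcal L$ on matrices such that $\|\mathcal L\|\leq C\theta^{-2}$ and $\mathcal L(R)=h(w)+O(\theta^2)$. Let $w(I')$ be the coordinate of $R(I')$. By~ii) of Lemma~\ref{flux},
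\begin{equation}\label{linear}
\mathcal L(M(I'))=d(I')\big(h(w(I'))+O(\theta)\big)\qquad\hbox{whenever $|w(I')|\leq 10$}\,.
\end{equation}
By~iii), passing from an arc to one of its halves changes $w$ by less than $1/100$.\par

Suppose that the sequence has been built up to an arc $I'$, and that $w'=w(I')$ satisfies $|w'|\leq 8$. At the beginning, $I'=I$ and $w'=0$. We halve $I'$ repeatedly, stopping along each branch at the first arc with $|w-w'|\geq 1$. If some branch never stops, it completes the sequence. Otherwise, by K\"onig's Lemma, $I'$ is divided into finitely many stopped arcs $I''$. They satisfy $1\leq|w(I'')-w'|\leq 1.01$, and $M(I')=\sum M(I'')$.\par

Let $e$ be a unit vector with $w'=-|w'|e$. We use the harmonic polynomial
\[
h(w)=\frac 14+4t+3t^2-|w-w'|^2\,,\qquad t=(w-w')\cdot e\,.
\]
Since $h(w')=1/4$, by~\eqref{linear} we have $\mathcal L(M(I'))>0$. Hence $\mathcal L(M(I''))>0$ for some stopped arc. But $h<-0.3$ when $|w-w'|\geq 1$ and $-1.01\leq t\leq 0.1$. So this arc has $t>0.1$, and then
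\[
|w(I'')|^2\leq|w'|^2-0.2\,|w'|+1.03\,.
\]
If $|w'|\geq 6$ this gives $|w(I'')|\leq|w'|\leq 8$, while if $|w'|<6$ the bound $|w(I'')|\leq 8$ is obvious. We extend the sequence down to $I''$ and repeat. All the arcs that we meet satisfy $|w|\leq 10$, which proves the lemma.
\end{proof}

\section{Fourth step: the No-Corner Lemma\label{sec:corner}}

We now show that the normal of a sheet cannot jump along the triple curve. The result resembles Lindel\"of's theorem, according to which a bounded holomorphic function cannot have two different one-sided limits at a boundary point. The proof uses the familiar device of testing the stability inequality with functions of the normal. The lemma is purely qualitative, so it does not matter that our norms are very weakly elliptic.

\begin{lemma}[No-Corner Lemma]\label{corner}
Let $\E$ be a minimal cluster for an elliptic norm. Let $y$ be a triple point near which $T$ is a $1$-dimensional topological manifold containing at most countably many wild points, and let $k\in\{1,2,3\}$. Then there are no vectors $b\in\S^2$ and $e\in\R^3$ such that the regular points $x\neq y$ near $y$ satisfy $\nu_k(x)\cdot b\geq 3/4$ and
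\begin{align*}
\nu_k(x)\cdot e\geq 1\quad\hbox{on one side of $y$}\,, && \nu_k(x)\cdot e\leq -1\quad\hbox{on the other side}\,.
\end{align*}
\end{lemma}
\begin{proof}
Assume that $b$ and $e$ exist, and write $\Sigma=\Sigma_k$. The constants may now depend on all the data. Let $\Gamma\subseteq T$ be an arc on which the assumptions hold, and which $y$ divides into two arcs $\Gamma'$ and $\Gamma''$. We take $r$ so small that $\overline B(y,r)$ meets only three chambers, meets $T$ only in $\Gamma$, and does not contain the endpoints of $\Gamma$. The set $K=\{y\}\cup(W\cap\Gamma)$ is compact and countable.

\step{I}{The stability inequality.}
Up to decreasing $r$, the form $Q$ in~\eqref{secondvar} is nonnegative on ${\rm C}^\infty_c(\Sigma\cap B(y,r))$. Indeed, since $y\notin\Sigma$, we could otherwise find two functions with disjoint supports on which $Q$ is negative. A linear combination of them with zero mean would contradict~(F4).\par

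By the quadratic area bound in~(F2), around each point of $K$ there are logarithmic cut-off functions with arbitrarily small support and arbitrarily small Dirichlet integral on $\Sigma$. We choose these integrals to be summable over $K$, and we extract a finite cover. In this way we obtain Lipschitz functions $0\leq\zeta_i\leq 1$, compactly supported in $B(y,r)\setminus K$, such that $\zeta_i\to 1$ pointwise in $B(y,r/2)\setminus K$ and $\int_\Sigma|\nabla\zeta_i|^2\leq C$.\par

Let $\gamma$ be a smooth function on $\S^2$ such that $\gamma(\nu_k(x))<0$ for all $x\in\Gamma\setminus K$, and let $u=\gamma(\nu)$. The normal of $\Sigma$ is continuous up to the regular points, so $\zeta_iu_+$ has compact support in $\Sigma$. After an integration by parts, the inequality $Q(\zeta_iu_+)\geq 0$ becomes
\begin{equation}\label{cacc}
\int_\Sigma\zeta_i^2\,u_+\,Lu\leq\int_\Sigma u_+^2\,G\nabla\zeta_i\cdot\nabla\zeta_i\leq C\,.
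\end{equation}

\step{II}{A curvature bound.}
We first choose $u=1-2\,\nu\cdot b$. Then $Lu=\tr(GA^2)\geq c|A|^2$, so~\eqref{cacc} gives
\begin{equation}\label{farnormals}
\int_{\Sigma\cap\{\nu\cdot b\leq 1/4\}}\zeta_i^2|A|^2\leq C\,.
\end{equation}
Next, observe that $e$ and $b$ are not parallel, and let $e'$ be a unit vector orthogonal to both. On the set $\Omega=\{\xi\in\S^2:\,\xi\cdot b\geq 1/4\}$, the functions $s=(\xi\cdot e)/(\xi\cdot b)$ and $t=(\xi\cdot e')/(\xi\cdot b)$ are coordinates, with $|t|\leq 4$. The function
\[
h=t+5-10s^2
\]
has no critical points in $\Omega$, and $h(\nu_k(x))\leq -1$ for $x\in\Gamma\setminus K$. We extend $h$ smoothly to $\S^2$, and we choose $u=\exp(\beta h(\nu))-1$, with $\beta$ large. Since the components of $\nu$ are in the kernel of $L$, the chain rule gives $|Lu|\leq C_\beta|A|^2$ everywhere, and
\[
Lu\geq\exp(\beta h(\nu))\Big(c\beta^2|A\nabla h(\nu)|^2-C\beta|A|^2\Big)\qquad\hbox{where $u\geq 0$}\,.
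\]
Since $\tr(GA)$ is constant and $G$ is positive definite, each principal curvature controls the other one up to an additive constant. Thus $|A\xi|^2\geq(c|A|^2-C)|\xi|^2$ for all tangent vectors $\xi$. Fixing $\beta$ large enough, we get $Lu\geq|A|^2-C$ wherever $u\geq 0$ and $\nu\in\Omega$. From~\eqref{cacc} and~\eqref{farnormals} we then obtain
\[
\int_{\Sigma\cap\{\nu\in\Omega\}}\zeta_i^2\,u_+|A|^2\leq C\,.
\]
If $\xi\in\Omega$ and $|\xi\cdot e|\leq 1/20$, then $|s|\leq 1/5$ and $h(\xi)\geq 3/5$. Setting $\Sigma'=\Sigma\cap\{|\nu\cdot e|\leq 1/20\}$, the last estimate, \eqref{farnormals} and Fatou's Lemma give
\begin{equation}\label{finitecurv}
\int_{\Sigma'\cap B(y,r/2)}|A|^2<+\infty\,.
\end{equation}

\step{III}{Conclusion.}
For almost every $\rho<r/2$, the sphere $\partial B(y,\rho)$ misses $K$ and is transversal to the smooth surface $\Sigma$ and to the ${\rm C}^1$ curve $\Gamma\setminus K$. Then $\overline\Sigma\cap\partial B(y,\rho)$ is a compact $1$-manifold with boundary $\Gamma\cap\partial B(y,\rho)$. The arc $\Gamma'$ crosses the sphere an odd number of times, so some component of this manifold joins $\Gamma'$ with $\Gamma''$. Along it, $\nu\cdot e$ runs through the whole interval $(-1,1)$. Hence
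\[
\int_{\Sigma'\cap\partial B(y,\rho)}|A|\,d\H^1\geq\frac 1{10|e|}\,.
\]
By the coarea formula, H\"older's inequality and~(F2), for every small $\rho$ we get
\[
\frac\rho{10|e|}\leq\int_{\Sigma'\cap B(y,\rho)}|A|\leq C\rho\,\bigg(\int_{\Sigma'\cap B(y,\rho)}|A|^2\bigg)^{1/2}\,.
\]
As $\rho\to 0$, this contradicts~\eqref{finitecurv}.
\end{proof}

\section{Proof of the main result\label{sec:proof}}

It remains to put the four steps together.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{norms}, it is enough to prove that all the $\delta$-faceted norms have the required property as soon as $\delta$ is small, depending on $m$ and $n$. If not, there are $\delta_j$-faceted norms, with $\delta_j\to 0$, and minimal clusters $\E^j$ for which the conclusion fails. After passing to a subsequence, renumbering and rescaling, we can apply Lemma~\ref{limit}. Let $\F$, $z$ and $B$ be as in Section~\ref{sec:select}. For large $j$, only three chambers meet $B$ and $T^j\cap B$ is a topological manifold. So our assumption implies that
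\begin{equation}\label{absurd}
W^{(n)}\cap B=\emptyset\,.
\end{equation}
Let $\bar N$ be the triple of $\F$ at $z$, and $\bar\mu=|\mu(\bar N)|>0$. Let $z'\in B$ be a point of the triple curve of $\F$, joined to $z$ by this curve within $B$, whose triple $\bar N'$ differs from $\bar N$. We fix a small $\theta>0$, depending on $n$, $\bar\mu$ and $|\bar N-\bar N'|$, and we set $\eps=\theta^3$. We take $r_0$ from Lemma~\ref{flux}, and then a large $j$, such that in particular $\delta=\delta_j<\eps$. Below, $C$ denotes constants which depend only on $n$ and on the fixed function $\psi$.

\step{I}{Two short arcs with different orientations.}
Let $s<r_0/10$ be small. The blow-ups of $\F$ at scale $s$, centered at triple points within distance $2s$ from $z$, are as close as we wish to the tangent junction at $z$. The same holds at $z'$. By Lemma~\ref{blow}, $T^j$ converges to the triple curve of $\F$. So we can take short arcs $I$ and $I'$, with $d(I)=d(I')=s$, starting at points of $T^j$ which tend to $z$ and $z'$. By the definition of $R(I)$, for large $j$ we have
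\begin{align}\label{twoarcs}
|N(I)-\bar N|\leq\theta\,, && |N(I')-\bar N'|\leq\theta\,.
\end{align}
Moreover, $I$ and $I'$ lie in the same connected component of $T\cap B$. To see this, it is enough to apply~\eqref{turning} to a fine chain of points of $T^j$ which follows the triple curve of $\F$ from $z$ to $z'$. From now on $j$ is fixed.

\step{II}{The labels.}
Let $V$ and $\sigma<\eps$ be as in Definition~\ref{faceted}. A \emph{label} is a choice of two indices $k<l$ and of two points $v_k,v_l\in V$. A regular point $x\in T\cap B$ \emph{has this label} if $\nu_k(x)\in D_{v_k}$ and $\nu_l(x)\in D_{v_l}$. By~iv) of Lemma~\ref{flux}, $N(x)$ is $\eps$-close to a triple with equal angles. In particular, $|\sum_k\nu_k(x)|\leq 3\eps$. We need four properties.\par

(a) \emph{A regular point has at most one label.} The caps are disjoint. Furthermore, the three normals cannot all belong to caps. Indeed they are coplanar, so the three centers would be pairwise non-parallel and have determinant at most $3\sigma$ in absolute value.\par

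(b) \emph{If $|\mu(N(x))|\geq\delta$, then $x$ has a label.} This follows from Lemma~\ref{norms}, because the tangent junction at $x$ is locally minimal.\par

(c) \emph{If $x$ and $x'$ have the same label, then $|N(x)-N(x')|\leq 10\eps$.} Indeed, two of the normals differ by at most $2\sigma$, and hence the third by at most $4\sigma+6\eps$.\par

(d) \emph{Let $y\in T\cap B$, and assume that near $y$ there are at most countably many wild points. Assume also that on each side of $y$ the nearby regular points share a label, and that all their triples are within $1/10$ from each other. Then the two labels coincide.}\par

To prove~(d), let $k$ be one of the indices of the first label, with center $v$. Let $b$ be the value of $\nu_k$ at one of the regular points under consideration, so that $\nu_k\cdot b\geq 3/4$ at all of them. Suppose first that $k$ is not an index of the second label, and let $w,w'$ be the centers of that label. The vectors $v,w,w'$ are pairwise non-parallel, so we can assume that $v\cdot(w\times w')>10\sigma$. On the first side, $\nu_k\cdot(w\times w')>9\sigma$. On the second side, $|\nu_k\cdot(w\times w')|\leq 2\sigma$, since the three normals are coplanar. Then $e=\sigma^{-1}w\times w'-4b$ contradicts Lemma~\ref{corner}. Thus $k$ is also an index of the second label, with some center $w$. If $w\neq v$, then $|v-w|>10\sigma$, and a large multiple $e$ of $v-w$ again contradicts Lemma~\ref{corner}. As this applies to both indices of the first label, (d) is proved.

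\step{III}{The induction.}
For $0\leq q\leq n$, set $\mu_q=(1-2^{-q-1})\bar\mu$. We prove the following claim by induction on $q$.\par
\smallskip
\emph{Let $U\subseteq T\cap B$ be relatively open, connected and disjoint from $W^{(q)}$. Assume that it contains a short arc $I_*$ with $|\mu(N(I_*))|\geq\mu_q$. Then all the regular points of $U$ have the same label. Moreover, the triples of all the regular points and of all the short arcs in $U$ are within $C\theta$ from $N(I_*)$.}\par
\smallskip
Let $q=0$, so that all the points of $U$ are regular. The arcs given by the Selection Lemma shrink to a point. So, by~iv) of Lemma~\ref{flux},
\begin{equation}\label{goodpoint}
\hbox{every short arc $\tilde I\subseteq U$ contains a point $x$ with $|N(x)-N(\tilde I)|\leq 11\theta$}\,.
\end{equation}
In particular, some point of $I_*$ satisfies $|\mu(N(x))|\geq\bar\mu/3$, and by~(b) it has a label. The points of $U$ with this label form a relatively closed set. By~(c) they all satisfy $|\mu|\geq\bar\mu/4>\delta$, so all the points close to them have some label. The labels are finitely many, and by~(a) they define disjoint closed sets. Hence our set is also open, and it coincides with $U$. The last assertion of the claim follows from~(c) and~\eqref{goodpoint}.\par

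Let now $q\geq 1$. The set $W\cap U$ is at most countable, being a finite union of discrete sets, and $W^{(q-1)}\cap U$ has no accumulation points in $U$. We call \emph{pieces} the connected components of $U\setminus W^{(q-1)}$. We observe that
\begin{equation}\label{goodarc}
\begin{gathered}
\hbox{for every short arc $\tilde I\subseteq U$, some piece contains a short arc}\\
\hbox{whose triple is within $11\theta$ from $N(\tilde I)$\,.}
\end{gathered}
\end{equation}
Indeed, the arcs given by the Selection Lemma eventually contain at most one point of $W^{(q-1)}$. One of the four halves of the halves of such an arc misses this point, and its rotation differs from that of the arc by at most $2\eps$.\par

Applying~\eqref{goodarc} to $I_*$, we find a piece which satisfies the assumptions of the claim for $q-1$, since $\mu_q-C\theta\geq\mu_{q-1}$. Its regular points share a label $\mathcal A$. By~(c), \emph{every} regular point with label $\mathcal A$ has its triple within $C\theta$ from $N(I_*)$. We say that a piece is \emph{good} if it satisfies the assumptions for $q-1$ and its label is $\mathcal A$. By the inductive hypothesis, the short arcs of any good piece have their triples within $C\theta$ from $N(I_*)$. The constant does not depend on the piece, so no error accumulates as we move along $U$.\par

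Consider a piece which shares an endpoint $y\in U$ with a good one. Take two very small arcs with the same value of $d$, starting from $y$ in the two directions. Their halves not containing $y$ lie in the two pieces, and the rotations of these halves differ by at most $3\eps$. Hence the new piece also satisfies the assumptions for $q-1$. Its regular points then share a label, and their triples are within $C\theta$ from $N(I_*)$. By~(d) this label is $\mathcal A$, so the new piece is good. Since $U$ is connected and the pieces are locally finite, they are all good. Together with~\eqref{goodarc}, this proves the claim.

\step{IV}{Conclusion.}
Let $U$ be the connected component of $T\cap B$ which contains the arcs $I$ and $I'$ of Step~I. By~\eqref{absurd} and~\eqref{twoarcs}, the claim applies with $q=n$ and $I_*=I$. It gives $|N(I)-N(I')|\leq C\theta$, and so $|\bar N-\bar N'|\leq C\theta$. This is false if $\theta$ was chosen small enough.
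\end{proof}

\begin{proof}[Proof of Corollary~\ref{double}]
We apply Theorem~\ref{main} with $m=2$ and $n=1$, and we take one of the resulting norms. The partial sums of its expansion in spherical harmonics are even and real-analytic, and they converge in ${\rm C}^2(\S^2)$. So their $1$-homogeneous extensions eventually belong to the same open set of elliptic norms. For any of these, $W^{(1)}\neq\emptyset$ for every minimal double bubble, hence $W$ is infinite.
\end{proof}

\begin{remark}
We point out three limits of the result. First, our norms are close to the Euclidean one in ${\rm C}^1$ but not in ${\rm C}^2$, and~\eqref{stab} gives no obstruction for norms which are ${\rm C}^2$-close to it. Second, the norms depend on $m$ and $n$, although not on the volumes. Third, we do not determine the size of the wild set. We expect it to be uncountable, but the argument above loses a little accuracy at each step of the induction, and so it only reaches the finite derived sets.
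\end{remark}

\end{document}
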